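\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\li}{{\mathfrak l}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Sb}{{\mathcal S}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
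\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title{BRST complexes and self-extensions of $\W$--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a BRST differential for the $\W$--algebra attached to an
arbitrary nilpotent element of a simple Lie algebra $\g$, at every
level. Such differentials had been found for particular algebras of
small rank. We prove that the resulting complex computes extensions of
the vacuum module. For all but finitely many levels the self-extensions
of this module form the cohomology of $\g$. In the principal case at
the critical level they form the exterior algebra of the normal bundle
to the space of regular opers. This carries over to $\W$--algebras the
homological algebra used by Frenkel and Teleman for affine Kac-Moody
algebras. The construction rests on a Darboux theorem for the affine
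vertex algebra.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a complex simple Lie algebra $\g$ with dual Coxeter number
$h^\vee$, and write $V^k$ for the vacuum module of level $k$ over its
affinization. Frenkel and Teleman \cite{FT} determined the
self-extensions of $V^k$ among the $G[[t]]$--integrable modules. At the
critical level $k=-h^\vee$ they are the differential forms on the space
$\on{Op}_{^L\g}(D)$ of opers on the disc for the Langlands dual Lie
algebra. At other levels only the scalars remain. The corresponding
absolute cohomology has an additional tensor factor
$H^\bullet(\g)$. As pointed out in \cite{FT}, these are the
semi-infinite cohomologies of $V^k\otimes V^{k'}$, where
$k+k'=-2h^\vee$. They are therefore computed by the BRST complex
\begin{equation} \label{affine complex}
V^k\otimes V^{k'}\otimes\La(\g),
\end{equation}
a DG vertex algebra in which $\La(\g)$ is the system of ghosts.

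Opers enter this subject through the Drinfeld--Sokolov reduction. It
produces from $V^k$ a vertex algebra $\W^k(\g,f)$ for each nilpotent
element $f\in\g$. For principal $f$ these algebras deform the functions
on opers, and it is they, rather than the $V^k$, that are identified
with their Langlands duals \cite{FF}. One would thus like to have the
complex \eqref{affine complex} for $\W$--algebras. The difficulty is
that the commutators of their generators are not linear in the
generators, so the Chevalley formula for the differential is not
available. The question whether a differential exists in general goes
back to the first example, found by Thierry-Mieg in 1987 \cite{TM}.

In this paper we answer it for all $\g$, $f$ and $k$. The algebra
$\W=\W^k(\g,f)$ has generators $W_a$, labeled by a basis of the
centralizer $\g^f$. Let $W'_a$ be the generators of the algebra $\W'$
of level $k'$, and attach to each index $a$ a pair of ghosts
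$b_a,c^a$. We prove that there is a local field
$$
q=\sum_a c^a(W_a+W'_a)+\text{higher terms}\ \in\
\W\otimes\W'\otimes\La(\g^f)
$$
of conformal weight $1$ whose residue $Q$ satisfies $Q^2=0$
(Theorem~\ref{main}). It is polynomial in the generators and in the
level. Hence any $\W$--module $M$ and $\W'$--module $M'$ give a complex
$M\otimes M'\otimes\La(\g^f)$, which is a DG module over a DG vertex
algebra. When $\W'$ has a one-dimensional quotient we obtain a
differential for $\W$ alone. For simply-laced $\g$ of rank $\ell$ and
Coxeter number $h$, and principal $f$, this gives the BRST operator of
the critical $\W$--string, at central charge
$2\ell(2h^2+2h+1)=26,100,246,\ldots$

We then show that this complex does for $\W$ what \eqref{affine
complex} does for $V^k$. With $M'=\W'$ it computes
$\on{Ext}^\bullet(\W,M)$ (Theorem~\ref{ext}). The self-extensions of
$\W$ are $H^\bullet(\g)$ for all but finitely many $k$, whatever the
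nilpotent element (Theorem~\ref{generic}). At the critical level, for
principal $f$, they are again described by opers
(Proposition~\ref{critical}).

The differential is obtained from that of \eqref{affine complex}. We
complete $V^k$ at the point $f$, and prove that the completion is the
tensor product of a $\beta\gamma$--system and $\W$. In the completed
complex \eqref{affine complex} the two $\beta\gamma$--systems cancel
against some of the ghosts, and what is left is
$\W\otimes\W'\otimes\La(\g^f)$. This algebra has finite-dimensional
weight spaces, so the completion disappears from the answer.

Let us describe the earlier work. The differential for the Virasoro
algebra is classical, see \cite{Fe}. For $\W_3$ it was found in
\cite{TM} and, for a pair of algebras, in \cite{BLNW1}; its cohomology
is the subject of the book \cite{BMP}. Some other quadratically
nonlinear algebras were treated in \cite{SSN}, and $\W_4$ and $\W B_2$
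in \cite{Ho,Zh}, all by direct calculation. A free field construction
for $\W_n$ was proposed in \cite{BLNW2}. For principal $f$, Dhillon
\cite{Dh} defined a functor of semi-infinite cohomology through a
duality of derived categories, using \cite{Ra}. That construction does
not produce a local differential. The idea that $\W$--strings should be
related to the complex \eqref{affine complex} comes from the physics of
$G/G$ models \cite{ASY,Sa}.

Our decomposition of $V^k$ is a vertex algebra analogue of Losev's
decomposition theorem for $U(\g)$ \cite{Lo}. The decoupling of free
fields goes back to \cite{GS}, and completions of vertex algebras along
their associated varieties were used in \cite{AKM}. The cancellation is
a version of the passage to a minimal model in deformation theory
\cite{Ko}. We do not prove that $Q$ is unique up to conjugation, and we
do not compare our complex with the functor of \cite{Dh}.

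Here is the plan. Section~\ref{limit} recalls the definition of $\W$
and introduces a limit in which $V^k$ becomes a system of free
fields. Section~\ref{formal} contains two general results on
deformations of such systems. We apply them in Section~\ref{decomp} to
decompose $V^k$, and in Section~\ref{brst} to construct the
differential. The relation with extensions is established in
Section~\ref{exts}, and the self-extensions are computed in
Section~\ref{self}.

\section{$\W$--algebras and the free field limit of the vacuum module}
\label{limit}

Vertex algebras are allowed to have an odd part. We denote the
translation operator by $\pa$ and put $[a_\la
b]=\sum_{n\geq0}\la^n a_{(n)}b/n!$. In a vertex algebra $A$ we write
$a\equiv b$ if $a-b\in\pa A$. The product $a_{(0)}b$ makes $A/\pa A$ a
Lie superalgebra, which acts on every $A$--module. An odd element $q$
will be called {\em nilpotent} if $q_{(0)}q\equiv0$. In this case
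$(q_{(0)})^2=0$ on every module. A {\em monomial} is a normally ordered
product of derivatives of generators, arranged in a fixed order.

For a symplectic vector space $(F,\omega)$, let $\Sb(F)$ be the
$\beta\gamma$--system generated by $F$, with $[u_\la
v]=\omega(u,v)$. For a vector space $U$ with a basis $\{u_\al\}$, let
$\La(U)$ be generated by odd fields $b_\al,c^\al$ of ghost numbers
$-1,1$, whose non-zero brackets are $[b_{\al\,\la}c^\al]=1$.

\begin{lem} \label{koszul}
Let $\{l_i\}$ be a basis of a Lagrangian subspace $U\subset F$. Put
$\T=\Sb(F)\otimes\La(U)$ and $\tau=\sum_i c^il_i$, and let $\T_+$ be
the span of the monomials other than $1$. Then $\tau_{(0)}\tau=0$, and
the complex $(\T_+,\tau_{(0)})$ has a contracting homotopy which
commutes with $\pa$.
\end{lem}

\begin{proof}
The first assertion holds because $U$ is isotropic. The creation
operators supercommute, so $\T$ is the symmetric superalgebra of
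$\C[\pa]\otimes(U\oplus F\oplus U^*)$, where $U$ and $U^*$ stand for
the spans of the $b_i$ and the $c^i$. The operator $\tau_{(0)}$ is the
derivation induced by the exact sequence $0\to U\to F\to U^*\to0$.
Split this sequence, extend the splitting to a derivation commuting
with $\pa$, and divide by the number of factors.
\end{proof}

Normalize the invariant form on $\g$ so that the long roots have square
$2$. Let $e,2x,f$ be an $\mathfrak{sl}_2$--triple (possibly zero), let
$\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the eigenspace decomposition of
$\on{ad}x$, and put $\chi=(f,\cdot)$. The form $\chi([u,v])$ has kernel
$\g^f\subset\g_{\leq0}$, and it is symplectic on the complement
$E=[e,\g]\supset\g_{>0}$. Choose a basis $u_\al\in\g_{j_\al}$ of $\g$
consisting of a basis of $E$ and a basis $\{u_a\}$ of $\g^f$. Latin
indices will always refer to the latter, and we set $\De_a=1-j_a\geq
1$. Denote the structure constants by $\mu^\gamma_{\al\beta}$.

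The vertex algebra $V^k$ is generated by $\g$, with $[u_\la
v]=[u,v]+k\la(u,v)$. We put $k'=-2h^\vee-k$ and mark the generators of
$V^{k'}$ with a prime. The differential of \eqref{affine complex} is
the zero mode of the nilpotent element
$$
q_{\on{aff}}=\sum_\al c^\al(u_\al+u'_\al)-\frac12\sum
\mu^\gamma_{\al\beta}c^\al c^\beta b_\gamma .
$$

The Drinfeld--Sokolov complex \cite{KRW} is
$V^k\otimes\Sb(\g_{1/2})\otimes\La(\g_{>0})$, where $\g_{1/2}$ carries
the form $\chi([u,v])$. Denote the generators of $\Sb(\g_{1/2})$ by
$\Phi_\al$, and put $\Phi_\al=0$ if $j_\al\neq\frac12$. The
differential is the zero mode of the nilpotent element
$$
q_{\on{DS}}=\sum_{j_\al>0}c^\al\bigl(u_\al+\chi(u_\al)+\Phi_\al\bigr)
-\frac12\sum_{j_\al,j_\beta>0}\mu^\gamma_{\al\beta}c^\al c^\beta
b_\gamma .
$$
Its zeroth cohomology is $\W=\W^k(\g,f)$. We set
$\W'=\W^{k'}(\g,-f)$. Since $f$ and $-f$ are conjugate, this algebra is
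isomorphic to $\W^{k'}(\g,f)$.

Both complexes are graded by {\em weight}. The fields $u_\al$,
$u'_\al$, $b_\al$ have weight $1-j_\al$, the field $c^\al$ has weight
$j_\al$, the field $\Phi_\al$ has weight $\frac12$, and $\pa$ raises
the weight by $1$. Then $q_{\on{aff}}$ and $q_{\on{DS}}$ have weight
$1$. For $j_\al\leq0$ put $\wh u_\al=u_\al+\sum
\mu^\gamma_{\al\beta}b_\gamma c^\beta$, the sum being over
$j_\beta,j_\gamma>0$. We need the following part of the structure
theorem for $\W$, which holds at all levels.

\begin{thm}[{\cite[Theorem 4.1]{KW}}, see also \cite{DSK}] \label{KW}
For each $a$ there is a cocycle $W_a$ of weight $\De_a$ such that
$W_a-\wh u_a$ is a linear combination of monomials in the $\wh u_\al$
and the $\Phi_\al$, each having at least two factors or at least one
derivative. The monomials in the $W_a$ span $\W$.
\end{thm}

We now pass to the free field limit. Let $\oo=\C[\ep,s]$, and let
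$V_\oo$ be the vertex algebra over $\oo$ generated by fields $y_u$,
linear in $u\in\g$, with
\begin{equation} \label{y bracket}
[y_{u\,\la}y_v]=-\chi([u,v])+\ep\,y_{[u,v]}+s\la(u,v).
\end{equation}
We write $y_\al=y_{u_\al}$. Let $V'_\oo$, with generators $y'_u$, be
defined in the same way with $\chi$ replaced by $-\chi$ and $s$ by
$-s-2h^\vee\ep^2$. Give $y_\al$ and $y'_\al$ the weight $1-j_\al$, and
give $\ep$ and $s$ the weight $0$.

There is a second grading, by {\em degree}, which is preserved by $\pa$
and is additive under all products. We put $\deg\ep=1$, $\deg s=2$, and
let each of the generators $y_\al,y'_\al,b_\al,c^\al,\Phi_\al$ have
degree $2\De-1$ if its weight is $\De$. Thus a monomial of weight $\De$
with $p$ factors and $n$ derivatives has degree
\begin{equation} \label{degree}
2\De-p-2n .
\end{equation}
An element is called {\em homogeneous} if it is so for the weight, the
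degree and the ghost number.

If we put $s=k\ep^2$ and invert $\ep$, the formulas
\begin{gather*}
u_\al\mapsto\ep^{2j_\al-1}y_\al-\chi(u_\al),\qquad
u'_\al\mapsto\ep^{2j_\al-1}y'_\al+\chi(u_\al),\\
b_\al\mapsto\ep^{2j_\al-1}b_\al,\qquad
c^\al\mapsto\ep^{1-2j_\al}c^\al,\qquad\Phi_\al\mapsto\Phi_\al
\end{gather*}
identify each of our two complexes with the degree zero part of the
corresponding algebra built from $V_\oo$ and $V'_\oo$. Denote this map
by $\iota$. Then
\begin{align}
\iota(q_{\on{aff}})&=\sum_\al c^\al(y_\al+y'_\al)-\frac\ep2\sum
\mu^\gamma_{\al\beta}c^\al c^\beta b_\gamma, \label{qaff}\\
\iota(q_{\on{DS}})&=\sum_{j_\al>0}c^\al(y_\al+\Phi_\al)-\frac\ep2
\sum_{j_\al,j_\beta>0}\mu^\gamma_{\al\beta}c^\al c^\beta b_\gamma.
\label{qds}
\end{align}
The right hand sides are defined over $\oo$. They are nilpotent over
$\oo$, because they are nilpotent for all $\ep\neq0$ and $\pa$ is split
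injective on the $\oo$--span of the monomials other than $1$.

We have $\iota(\wh u_\al)=\ep^{1-2\De}(y_\al+O(\ep))$, where $\De$ is
the weight of $u_\al$. Hence a monomial in Theorem~\ref{KW} with $p$
factors and $n$ derivatives is mapped into a multiple of
$\ep^{p+2n-2\De_a}$, and so
\begin{equation} \label{leading}
\ep^{2\De_a-1}\iota(W_a)=y_a+O(\ep).
\end{equation}

Finally, at $\ep=s=0$ the algebra $V_\oo$ becomes
\begin{equation} \label{V0}
\Sb(E)\otimes R_0,\qquad R_0=\C[\pa^ny_a]_{a;\,n\geq0},
\end{equation}
where $R_0$ is commutative and $E$ carries the form $-\chi([u,v])$.

\section{Generalities on formal vertex algebras} \label{formal}

In this section $\oo$ denotes $\C[\ep,s]$ or $\C[\ep]$, and $\mm$ is
the ideal of polynomials without constant term. A {\em formal vertex
algebra} is an inverse limit $A=\varprojlim A/\mm^nA$ of vertex
algebras free over $\oo/\mm^n$. Examples are the completions $\wh V$
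and $\wh V'$ of $V_\oo$ and $V'_\oo$. If $g\in\mm A$ is even, then
$\exp(g_{(0)})$ is an automorphism of $A$.

We only consider the case in which $A_0=A/\mm A$ is a tensor product of
$\beta\gamma$--systems, ghost systems and a freely generated
commutative vertex algebra. Then $\pa$ is injective on the span of the
monomials other than $1$. It follows that $\pa A\cap\mm^nA=\pa(\mm^nA)$,
so congruences modulo $\pa A$ may be solved one order at a time. All
homotopies below preserve the weight and the degree. Our constructions
therefore produce homogeneous elements from homogeneous data.

\begin{prop} \label{split}
Suppose that $A_0=\Sb(F)\otimes B_0$. Then $\Sb(F)$ lifts to a vertex
subalgebra of $A$. Its commutant $B$ is a formal vertex algebra with
$B/\mm B=B_0$, and $A=\Sb(F)\hot B$.
\end{prop}

\begin{proof}
Let $\{l_i\}$ be a basis of $F$ and $\omega_{ij}=\omega(l_i,l_j)$. Let
$\Theta$ be the commutative vertex superalgebra freely generated by odd
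fields $\theta^i$. Given lifts $\wt l_i\in A$, put
$v=\sum_i\theta^i\,\wt l_i\in\Theta\hot A$. Then
$$
v_{(0)}v=\sum_{i,j,n}\frac1{n!}(\pa^n\theta^i)\,\theta^j\;\wt
l_{i(n)}\wt l_j .
$$
By skew-symmetry, the variational derivatives of this element with
respect to the $\theta^j$ recover all the products $\wt l_{i(n)}\wt
l_j$, $n\geq0$. So the $\wt l_i$ satisfy the relations of $\Sb(F)$ if
and only if $v_{(0)}v\equiv\varpi$, where
$\varpi=\sum\omega_{ij}\theta^i\theta^j$.

Suppose that $v_{(0)}v\equiv\varpi+r$, where $r$ is quadratic in the
$\theta^i$ and has coefficients in $\mm^nA$, $n\geq1$. The Jacobi
identity gives $v_{(0)}v_{(0)}v\equiv0$, and $\varpi$ is central. Hence
$\delta r\equiv0$ modulo $\mm^{n+1}$, where $\delta$ is the operator
$v_{(0)}$ on $\Theta\otimes A_0$. This operator acts only on the factor
$\Theta\otimes\Sb(F)$, as the derivation
$l_j\mapsto\sum_i\omega_{ij}\theta^i$, $\theta^i\mapsto0$. As in
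Lemma~\ref{koszul}, it has a contracting homotopy on the monomials
other than $1$ which commutes with $\pa$. Therefore $r\equiv-2\delta
v'$ modulo $\mm^{n+1}$, where $v'$ is linear in the $\theta^i$.
Integrating by parts, we may take $v'=\sum_i\theta^i\psi_i$ with
$\psi_i\in\mm^nA$. After replacing $\wt l_i$ by $\wt l_i+\psi_i$, the
relations hold modulo $\mm^{n+1}$. In the limit we obtain the required
lift.

The modes of the $\wt l_i$ now generate a Weyl algebra acting on
$A/\mm^nA$. The annihilation operators commute, and almost all of them
kill a given vector. They are locally nilpotent, since they act by
partial derivatives on each $\mm^iA/\mm^{i+1}A$. Such a module is the
tensor product of the Fock module $\Sb(F)$ and the joint kernel of the
annihilation operators, and passing to this kernel is an exact
functor. The kernel is the commutant of $\Sb(F)$, and the remaining
assertions follow.
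\end{proof}

The second result removes a contractible factor from a differential.

\begin{prop} \label{transfer}
Let $\T$ and $\tau$ be as in Lemma~\ref{koszul}, and let $B$ be a
formal vertex algebra graded by ghost number. Let $q\in\T\hot B$ be a
nilpotent element of ghost number $1$ whose reduction modulo $\mm$ is
$\tau+r_0$, with $r_0\in B_0$. Then there are an automorphism $\gamma$
of $\T\hot B$, equal to the identity modulo $\mm$, and a nilpotent
element $r\in B$ lifting $r_0$, such that
$$
\gamma(q)\equiv\tau+r .
$$
The inclusion $(B,r_{(0)})\to(\T\hot B,(\tau+r)_{(0)})$ is a homotopy
equivalence.
\end{prop}

\begin{proof}
The decomposition $\T\hot B=B\oplus(\T_+\hot B)$ is preserved by $\pa$,
by $\tau_{(0)}$ and by the modes of the elements of $B$. The homotopy
of Lemma~\ref{koszul} anticommutes with $r_{(0)}$ for each odd $r\in
B$. This proves the last assertion, once $r$ is constructed. It also
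shows that
$$
(\T_+\otimes B_0)/\pa(\T_+\otimes B_0)
$$
is acyclic for the differential $\delta=(\tau+r_0)_{(0)}$.

Suppose that $q\equiv\tau+r+z$, where $r\in B$ lifts $r_0$ and
$z\in\mm^n(\T_+\hot B)$, $n\geq1$. Modulo $\mm^{n+1}$ we have
$$
0\equiv q_{(0)}q\equiv r_{(0)}r+2\delta z .
$$
The two terms lie in different summands, so $\delta z\equiv0$. Hence
$z\equiv\delta g$ modulo $\mm^{n+1}$ for some even $g\in\mm^n(\T_+\hot
B)$ of ghost number $0$. Since $g_{(0)}q\equiv-q_{(0)}g$, we find that
$$
\exp(g_{(0)})\,q\equiv\tau+r\quad\text{modulo }\mm^{n+1}.
$$
Thus $\exp(g_{(0)})q$ has the same form as $q$, with $n+1$ in place of
$n$. The product of these automorphisms converges to $\gamma$. In the
limit $r_{(0)}r=(\tau+r)_{(0)}(\tau+r)\equiv0$, and projecting to $B$
we see that $r$ is nilpotent in $B$.
\end{proof}

We denote by $\pi:\T\hot B\to B$ the projection along $\T_+\hot B$. It
is homotopy inverse to the inclusion.

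\section{Decomposition of the vacuum module} \label{decomp}

By \eqref{V0} and Proposition~\ref{split}, we have
\begin{equation} \label{darboux}
\wh V=\Sb(E)\hot\wh R,\qquad\wh R/\mm\wh R=R_0 .
\end{equation}
Choose homogeneous lifts $w_a\in\wh R$ of the $y_a$. The monomials in
the $w_a$ form a topological basis of $\wh R$. There are finitely many
of them in each weight, because $\De_a\geq1$. Since $\ep$ and $s$ have
positive degrees, every homogeneous element of $\wh R$ is a finite
linear combination of these monomials with coefficients in $\oo$. So
their $\oo$--span $R$ is an ordinary vertex algebra over $\oo$.

Let $R^k$ be the specialization of $R$ at $\ep=1$, $s=k$. It is freely
generated by the $w_a$, with structure constants polynomial in $k$. A
subscript $k$ will indicate the specialization $s=k\ep^2$, which leaves
$\ep$ as a variable. Then $R^k$ is also the degree zero part of
$R_k[\ep^{-1}]$.

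\begin{thm} \label{decomposition}
For every $k$ there is an isomorphism of graded vertex algebras
$\W\simeq R^k$. It takes $\ep^{2\De_a-1}W_a$ to a homogeneous element
$\wt w_a\in R_k$ which is congruent to $y_a$ modulo $\ep$.
\end{thm}

\begin{proof}
By \eqref{darboux}, the completed Drinfeld--Sokolov complex is
$$
\wh V_k\hot\Sb(\g_{1/2})\hot\La(\g_{>0})=\T\hot\wh R_k,\qquad
\T=\Sb(E\oplus\g_{1/2})\otimes\La(\g_{>0}).
$$
The vectors $y_\al+\Phi_\al$, $j_\al>0$, span an isotropic subspace of
$E\oplus\g_{1/2}$. Indeed, $\chi([u_\al,u_\beta])$ vanishes unless
$j_\al=j_\beta=\frac12$, and in this case the contributions of the two
summands cancel. This subspace is Lagrangian, because
$\dim\g^f=\dim\g_0+\dim\g_{1/2}$ and hence $\dim
E+\dim\g_{1/2}=2\dim\g_{>0}$.

By \eqref{qds}, Proposition~\ref{transfer} applies to
$\iota(q_{\on{DS}})$ with $r_0=0$. The resulting element $r$ is zero,
since $\wh R_k$ has no elements of ghost number $1$. So the cohomology
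of the completed complex is the formal vertex algebra $\wh R_k$, and
the class of a cocycle $z$ is $\pi\gamma(z)$. Composing with $\iota$,
we obtain a homomorphism from $\W$ to the degree zero part of $\wh
R_k[\ep^{-1}]$. It preserves weights, so it takes values in $R^k$.

By \eqref{leading}, the element $\wt
w_a=\pi\gamma(\ep^{2\De_a-1}\iota(W_a))$ is a homogeneous lift of
$y_a$. The monomials in the $\wt w_a$ therefore form a basis of $R_k$
over $\C[\ep]$. The monomials in the $W_a$ span $\W$ and are mapped to
a basis of $R^k$, so our homomorphism is bijective.
\end{proof}

In the same way $\wh V'=\Sb(E')\hot\wh R'$, where $E'$ is $E$ with the
opposite form. The specialization of $R'$ at $\ep=1$, $s=k$ is $\W'$.
We denote the corresponding generators by $w'_a$, $\wt w'_a$ and
$W'_a$.

\section{The BRST complex} \label{brst}

Consider the vertex algebra
$$
\K=\W\otimes\W'\otimes\La(\g^f).
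$$
The ghosts $b_a$ and $c^a$ have weights $\De_a$ and $1-\De_a$. The only
derivatives of generators whose weight is not positive are finitely
many of the $\pa^nc^a$, and these are odd. Therefore the weight spaces
of $\K$ are finite-dimensional, and the weights are bounded below.

By a {\em BRST current} we mean a nilpotent element $q\in\K$ of weight
$1$ and ghost number $1$ of the form
\begin{equation} \label{current}
q=\sum_ac^a(W_a+W'_a)+q_+,
\end{equation}
where $q_+$ is a linear combination of monomials, each having at least
three factors or at least one derivative. Its zero mode $Q=q_{(0)}$
makes $\K$ a DG vertex algebra. For any modules $M$ over $\W$ and $M'$
over $\W'$, it makes $M\otimes M'\otimes\La(\g^f)$ a DG module over
$\K$.

\begin{thm} \label{main}
A BRST current exists for every simple Lie algebra $\g$, every
nilpotent element $f$ and every level $k$. In terms of the generators
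$w_a$ and $w'_a$, it may be chosen with coefficients polynomial in $k$.
\end{thm}

\begin{proof}
The completion of the complex \eqref{affine complex} is $\wh C=\wh
V\hot\wh V'\hot\La(\g)$. Using \eqref{darboux} and the decomposition
$\g=E\oplus\g^f$, we write it as $\T\hot B$, where
$$
\T=\Sb(E\oplus E')\otimes\La(E),\qquad B=\wh R\hot\wh R'\hot\La(\g^f).
$$
By \eqref{qaff}, the reduction of $\iota(q_{\on{aff}})$ modulo $\mm$ is
$\tau+r_0$, where
$$
\tau=\sum_{u_\al\in E}c^\al(y_\al+y'_\al),\qquad
r_0=\sum_ac^a(y_a+y'_a).
$$
The vectors $y_\al+y'_\al$, $u_\al\in E$, span the diagonal of $E\oplus
E'$, which is Lagrangian. Proposition~\ref{transfer} gives a nilpotent
element $r\in B$ lifting $r_0$. It is homogeneous of weight $1$, degree
$0$ and ghost number $1$.

There are finitely many monomials in $w_a,w'_a,b_a,c^a$ of a given
weight. So the homogeneous elements of $B$ lie in
$$
\K_\oo=R\otimes_\oo R'\otimes\La(\g^f).
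$$
This applies to $r$, and also to the element of weight $0$ whose
derivative is $r_{(0)}r$. Hence $r$ is a nilpotent element of
$\K_\oo$. Let $q$ be its specialization at $\ep=1$, $s=k$. It is
nilpotent and polynomial in $k$, and by Theorem~\ref{decomposition} it
is an element of $\K$.

It remains to check \eqref{current}. Put $s=k\ep^2$ and expand $r$ in
the monomials in $\wt w_a,\wt w'_a,b_a,c^a$. By \eqref{degree}, the
coefficient of a monomial with $p$ factors and $n$ derivatives is a
multiple of $\ep^{p+2n-2}$. The terms which survive modulo $\ep$ add up
to $\sum_ac^a(\wt w_a+\wt w'_a)$, and all other terms have $p+2n\geq3$.
\end{proof}

The proof also relates the two BRST complexes. The map $\pi\gamma:\wh
C\to B$ is a homogeneous homotopy equivalence, and its inverse
$\gamma^{-1}|_B$ respects all products. Therefore
\begin{equation} \label{rho}
\rho=\pi\gamma\iota:\ V^k\otimes V^{k'}\otimes\La(\g)\longrightarrow\K
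\end{equation}
is a map of complexes which induces a homomorphism of vertex algebras
on cohomology. In particular, the algebra computed in \cite{FT} maps to
the cohomology of $\K$, for each $f$.

\begin{cor}
Let $\g$ be simply-laced, of rank $\ell$ and Coxeter number $h$, let
$f$ be principal, and let $k+h=-h/(h+1)$, so that $\W$ has central
charge $2\ell(2h^2+2h+1)$. Then $\W\otimes\La(\g^f)$ contains a
nilpotent element of weight $1$ and ghost number $1$ of the form
$\sum_ac^aW_a+q_+$, with $q_+$ as in \eqref{current}.
\end{cor}

\begin{proof}
We have $k'+h=h/(h+1)$. By the coset theorem \cite{ACL}, the simple
quotient of $\W'$ is the commutant of the diagonal $L_1(\g)$ in
$L_0(\g)\otimes L_1(\g)$, where $L_m(\g)$ is the simple affine vertex
algebra. This commutant is $\C$. Apply the homomorphism $\W'\to\C$ to
$q$.
\end{proof}

\begin{remark}
For $f=0$ we have $E=0$, and $q=q_{\on{aff}}$. For
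$\g=\mathfrak{sl}_2$ and $f\neq0$, the only monomials of weight $1$ and
ghost number $1$ are $cW$, $cW'$, $bc\,\pa c$ and $\pa^2c$. Away from
the critical level we thus recover the usual differential for two
Virasoro algebras, whose central charges
$13\mp6\bigl(k+2+(k+2)^{-1}\bigr)$ add up to $26$.\qed
\end{remark}

\section{Extensions of $\W$--modules} \label{exts}

Let $\G$ be the category of graded $\W$--modules
$M=\bigoplus_{n\in\frac12\Z}M_n$ with $M_n=0$ for $n\ll0$, on which the
mode $W_{a(m)}$ has weight $\De_a-m-1$. Morphisms preserve the
grading. For $N\geq0$, let $\G_N$ be the subcategory in which $M_n=0$
for $n<-N$. For $n\geq-N$, the exact functor $M\mapsto M_n$ on $\G_N$
is represented by a projective module $P_n$, the universal object of
$\G_N$ generated by a vector of weight $n$.

We filter $P_n$ by giving each mode of $W_a$ the {\em order}
$\De_a$. Let $\OO$ be the polynomial algebra in the variables
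$W_{a(m)}$, $m\in\Z$. Write $\OO=\OO^+\otimes\OO^-$, where $\OO^-$ is
generated by the variables of negative weight and $\OO^+$ by the
others. The following Poincar\'e--Birkhoff--Witt theorem is of the kind
proved in \cite{Ar}. In our situation it follows quickly from
Theorem~\ref{decomposition}.

\begin{lem} \label{pbw}
We have $\on{gr}P_n=\OO^+\otimes(\OO^-/\OO^-_{<-N-n})$, where the
subscript refers to the weight.
\end{lem}

\begin{proof}
For $m\geq0$ the element $W_{a(m)}W_b$ has weight at most
$\De_a+\De_b-1$. Hence commutators of modes lower the order, and
$\on{gr}P_n$ is a quotient of the right hand side. We must show that
the ordered products of modes which correspond to its monomial basis
are linearly independent in $P_n$.

Let $\li$ be the Lie algebra over $\C[\ep]$ spanned by $1$ and the
modes of the fields $y_\al$ in \eqref{y bracket}, with $s=k\ep^2$. The
modes of negative weight span a subalgebra $\li^-$. Let $\PP$ be the
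$\li$--module induced from the module $U(\li^-)/U(\li^-)_{<-N-n}$ over
$\li^-\oplus\C[\ep]1$, with its generator placed in weight $n$. It is
free over $\C[\ep]$, and its weights are at least $-N$.

Complete each weight space of $\PP$ with respect to $\ep$, and then
invert $\ep$. Since $\W\simeq R^k\subset\wh V_k[\ep^{-1}]$, the result
is an object of $\G_N$, and it receives a map from $P_n$. The field
$\ep^{2\De_a-1}W_a=\wt w_a$ acts on $\PP/\ep\PP$ as $y_a$. After
multiplication by powers of $\ep$, our ordered products therefore
reduce modulo $\ep$ to a part of the Poincar\'e--Birkhoff--Witt basis
of $\PP/\ep\PP$. So they are linearly independent.
\end{proof}

\begin{thm} \label{ext}
Let $q$ be any BRST current. For $M\in\G$ there is a natural
isomorphism
$$
\on{Ext}^\bullet_{\G}(\W,M)\simeq
H^\bullet\bigl(M\otimes\W'\otimes\La(\g^f),Q\bigr)_0,
$$
where the subscript denotes the component of weight $0$.
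\end{thm}

\begin{proof}
Put $\A=\W'\otimes\La(\g^f)$. Its weight spaces $\A_n$ are
finite-dimensional and vanish for $n\ll0$. For $M\in\G_N$ we have
$$
(M\otimes\A)_0=\on{Hom}(P^\bullet,M),\qquad
P^\bullet=\bigoplus_{n\leq N}P_{-n}\otimes\A_n^* .
$$
The operator $Q$ is functorial in $M$, so it comes from a differential
on $P^\bullet$. Thus $P^\bullet$ is a bounded complex of projective
objects of $\G_N$. The cocycle $1\otimes1\in\W\otimes\A$ defines a map
of complexes $P^\bullet\to\W$, and we claim that it is a
quasi-isomorphism. This will prove the theorem with $\G_N$ in place of
$\G$, for each $N$. The isomorphisms are compatible as $N$ grows,
being morphisms of $\delta$--functors which agree in degree $0$. Since
a Yoneda extension involves finitely many modules, the theorem for $\G$
follows.

Give the modes of $W_a$, $W'_a$ and $b_a$ the order $\De_a$, and the
modes of $c^a$ the order $-\De_a$. This defines an exhaustive
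filtration of $P^\bullet$ which is bounded below, so it is enough to
prove the claim for the associated graded. A monomial of weight $1$
with $m$ factors of type $c$ and $n$ derivatives has order $1-m-n$. By
\eqref{current}, the differential on $\on{gr}P^\bullet$ is therefore
induced by the zero mode of $\sum_ac^aF_a$, where
$$
F_a=W_a+W'_a+\text{(terms of degree at least $2$ in the $W_b$ and
$W'_b$)} .
$$
Here the modes of $\W$ act by multiplication on $\on{gr}P_n$, and the
modes $W'_{a(m)}$ with $m\geq0$ act by zero on $\on{gr}\W'$.

The part of $\on{gr}P^\bullet$ of a given weight and order is
finite-dimensional. We may thus pass to an associated graded twice
more. First we filter by the number of modes of $\W$ minus the number
of modes of $\W'$, shifted by the cohomological degree. This removes
the nonlinear terms of $F_a$. Next we filter by the weight of the part
of $\A$ built from the $W'_a$ and the $b_a$. This removes the terms
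$c^a_{(-m-1)}W_{a(m)}$ with $m<0$. The map to $\on{gr}\W$ is
homogeneous for both underlying gradings. The differential that remains
is induced by $d'+d''$, where
$$
d'=\sum_{a;\,m<0}c^a_{(-m-1)}W'_{a(m)},\qquad
d''=\sum_{a;\,m\geq0}c^a_{(-m-1)}W_{a(m)} .
$$

The operator $d'$ preserves each $\A_n$. It is the Koszul differential
on the algebra generated by the $\pa^iW'_a$ and the $\pa^ib_a$, whose
cohomology is $\C$. So we are left with $d''$. By Lemma~\ref{pbw}, it
gives a quotient of the Koszul complex of $\OO$ with respect to the
variables $W_{a(m)}$, $m\geq0$. The Koszul generator attached to
$W_{a(m)}$ is dual to $c^a_{(-m-1)}$ and has the same weight as
$W_{a(m)}$.

To describe the quotient, write a monomial as $x^+\xi^+x^-\xi^-$. Here
$x^\pm\in\OO^\pm$, and $\xi^\pm$ are products of the Koszul generators
attached to variables in $\OO^\pm$. By Lemma~\ref{pbw}, this monomial
is retained exactly when
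$$
\on{wt}(x^-\xi^-)\geq-N-\on{wt}(\xi^+).
$$
The Koszul differential of $\OO^-$ preserves both sides of this
inequality, and it is acyclic when $\on{wt}(x^-\xi^-)\neq0$. The
monomials with $x^-\xi^-=1$ are all retained, since
$\on{wt}(\xi^+)\geq0$. They form the entire Koszul complex of $\OO^+$
with respect to its variables with $m\geq0$. This is a resolution of
$\C[W_{a(m)}]_{m<0}=\on{gr}\W$, which proves the claim.
\end{proof}

Shifting the grading of $M$ gives the other weight components. In
particular, the graded vector space $H^\bullet(\K,Q)$ consists of the
extensions between shifts of the vacuum module, and does not depend on
the choice of the BRST current.

\section{Self-extensions of the vacuum module} \label{self}

Let $q$ be the current constructed in Theorem~\ref{main}. The
undifferentiated ghosts $c^\al$ generate a subcomplex of \eqref{affine
complex}, which is the Chevalley complex of $\g$. The map \eqref{rho}
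therefore gives a homomorphism of algebras $H^\bullet(\g)\to
H^\bullet(\K,Q)$.

\begin{thm} \label{generic}
For $k\neq-h^\vee$ the cohomology of $\K$ is concentrated in weight
$0$. For all but finitely many $k$ the homomorphism $H^\bullet(\g)\to
H^\bullet(\K,Q)$ is an isomorphism, and hence
$$
\on{Ext}^\bullet_{\G}(\W,\W)\simeq H^\bullet(\g).
$$
\end{thm}

\begin{proof}
Let $k\neq-h^\vee$. It is well known that in \eqref{affine complex} the
sum of the two Sugawara vectors and the conformal vector of the ghosts
is the coboundary of
$$
\Gamma=\frac1{2(k+h^\vee)}\sum_\al b_\al(u^\al-u'^\al),
$$
where $\{u^\al\}$ is the basis dual to $\{u_\al\}$. The total current
of $x\in\g$ is the coboundary of the corresponding ghost $b_x$. So the
weight operator is the anticommutator of the differential with
$\Gamma_{(1)}-(b_x)_{(0)}$. The elements $\iota(\Gamma)$ and
$\iota(b_x)$ have poles of finite order in $\ep$, so the same identity
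holds on $\wh C_k[\ep^{-1}]$. This complex is homotopy equivalent to
$B_k[\ep^{-1}]$, whose weight spaces are those of $\K$ tensored with
$\C(\!(\ep)\!)$. The first assertion follows.

For the second assertion we let $s$ vary. By \eqref{qaff}, the
undifferentiated ghosts generate a subcomplex
$\bigwedge^\bullet\g^*\otimes\oo$ of $\wh C$, whose differential is
$\ep$ times that of Chevalley. The restriction of $\pi\gamma$ to it is
a homogeneous map of complexes
$$
\varphi:\ \textstyle\bigwedge^\bullet\g^*\otimes\oo\longrightarrow\K_\oo .
$$
We claim that $\varphi$ becomes a quasi-isomorphism when we put $\ep=0$
and invert $s$.

At $\ep=0$ the creation operators supercommute. Hence $\wh C/\ep\wh C$
is the $s$--adic completion of the symmetric superalgebra of the free
$\C[s]$--module $L$ spanned by the derivatives of
$y_\al,y'_\al,b_\al,c^\al$. The differential is the derivation induced
by the following differential on $L$:
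\begin{gather*}
b_\al\mapsto y_\al+y'_\al,\qquad y_u+y'_u\mapsto0,\qquad
c^\al\mapsto0,\\
y_u\mapsto\sum_\al\bigl(s(u_\al,u)\,\pa c^\al-\chi([u_\al,u])\,
c^\al\bigr).
\end{gather*}
The derivatives of the $b_\al$ and the $y_\al+y'_\al$ span an acyclic
subcomplex. Once $s$ is inverted, the last map is injective on the
derivatives of the $y_\al$, and the undifferentiated $c^\al$ form a
basis of its cokernel. So the inclusion of $\g^*\otimes\C[s^{\pm1}]$ in
$L[s^{-1}]$ is a quasi-isomorphism.

We must check that the completion does not interfere. Each weight
component of $L$ has finite rank. Over $\C[[s]]$ we may therefore write
$L=L_1\oplus L_2$, where $L_2$ is contractible and the differential of
$L_1$ is divisible by $s$. A basis of $L_1$ has the same weights and
parities as a basis of the cohomology of $L/sL$, which is given by the
$\pa^n y_a$ and the $\pa^nc^a$. Hence $\on{Sym}L_1$ has finite rank in
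each weight. The complex $\wh C/\ep\wh C$ is homotopy equivalent to
$\on{Sym}L_1$, weight by weight. After inverting $s$, the cohomology of
$\on{Sym}L_1$ is the symmetric superalgebra of the cohomology of $L_1$,
that is, $\bigwedge^\bullet\g^*\otimes\C(\!(s)\!)$. Since $\pi\gamma$
is a homotopy equivalence, this proves the claim.

The weight $0$ part of the cone of $\varphi$ is a bounded complex of
free graded $\oo$--modules of finite rank. The points $(\ep,s)$ at
which it is not exact form a closed subset of the plane, stable under
the maps $(\ep,s)\mapsto(z\ep,z^2s)$, $z\in\C^\times$. By the claim,
this subset is not the whole plane. So it contains finitely many of the
points $(1,k)$. For the remaining $k\neq-h^\vee$ we obtain the desired
isomorphism, since $H^\bullet(\g)$ also lies in weight $0$. The last
assertion follows from Theorem~\ref{ext}.
\end{proof}

\begin{remark}
Theorem~\ref{generic} says that, at a generic level, the map
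\eqref{rho} identifies the semi-infinite cohomology of $V^k\otimes
V^{k'}$ with that of $\W\otimes\W'$. For $f=0$ the only exceptional
level is the critical one, by \cite{FT}. We have not determined the
exceptional levels for other $f$.\qed
\end{remark}

We finish with the critical level $k=k'=-h^\vee$, for principal $f$. By
\cite{FF}, the algebras $\W$ and $\W'$ are then commutative, and $\W$
is the algebra of functions on $\on{Op}_{^L\g}(D)$. The modes
$W_{a(m)}$, $m\in\Z$, are coordinates on the space
$\on{Op}_{^L\g}(D^\times)$ of opers on the punctured disc. Those with
$m\geq0$ are the equations of $\on{Op}_{^L\g}(D)$ in it.

\begin{prop} \label{critical}
Let $f$ be principal and $k=-h^\vee$. For any BRST current there is an
isomorphism of graded vector spaces
$$
H^\bullet(\K,Q)\simeq\on{Fun}(\on{Op}_{^L\g}(D))\otimes
\bigwedge{}^\bullet\bigl(c^a_{(-m-1)}\bigr)_{a;\,m\geq0}.
$$
The right hand side is the space of sections of the exterior algebra of
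the normal bundle of $\on{Op}_{^L\g}(D)$ in $\on{Op}_{^L\g}(D^\times)$.
\end{prop}

\begin{proof}
By Theorem~\ref{ext}, we are free to choose the current. Since $\W$ and
$\W'$ are commutative, $\sum_ac^a(W_a+W'_a)$ is a BRST current. Its
zero mode is the Koszul differential $\pa^nb_a\mapsto\pa^n(W_a+W'_a)$,
whose cohomology is the right hand side. The generator $c^a_{(-m-1)}$
is dual to the equation $W_{a(m)}=0$.
\end{proof}

\end{document}
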